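\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\title[Moduli schemes without boundary]
{Moduli schemes of canonically polarized manifolds without boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notations}[thm]{Notations}
\newtheorem{claim}[thm]{Claim}
\newtheorem{constr}[thm]{Construction}
\newtheorem{setup}[thm]{Set-up}
\newtheorem{conventions}[thm]{Conventions}
\numberwithin{equation}{thm}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sQ}{{\mathcal Q}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
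\newcommand{\BH}{{\mathbb H}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\End}{{\rm End}}
\newcommand{\Def}{{\rm Def}}
\newcommand{\pr}{{\rm pr}}
\begin{document}
\begin{abstract}
Let $M_h$ be the moduli scheme of canonically polarized manifolds with Hilbert polynomial $h$. We show that $M_h$ can have projective connected components of positive dimension. Hence there are non-rigid manifolds with an ample canonical sheaf which have no singular stable degeneration. More precisely, for each $n\geq 2$ a non-singular projective curve is isomorphic to a connected component of a moduli scheme of canonically polarized $n$-folds if and only if it is defined over $\overline{\Q}$. Projective spaces of all dimensions occur as components, too. For threefolds with an ample canonical sheaf and an arbitrary polarization we find projective components of every dimension.

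The manifolds are obtained by inserting one double fibre in a rigid Kodaira fibration. The position of this fibre is the only modulus.
\end{abstract}
\maketitle
\tableofcontents
\renewcommand{\thethm}{\arabic{thm}}

Let $M_h$ be the coarse moduli scheme of complex projective manifolds $X$ with $\omega_X$ ample and with Hilbert polynomial $h$. It is quasi-projective by \cite{V1}. In \cite{V2} Viehweg constructs a compactification of $(M_h)_{\rm red}$ to which the ample determinant sheaves extend in a natural way, and by now one also has the modular compactification by stable varieties (see \cite{Kol}). Neither construction tells whether anything has to be added.

For curves the boundary is never empty. For surfaces the closures of many components have been worked out, for example in \cite{vO}, \cite{AP} and \cite{Ro}, and singular surfaces appear as soon as there are moduli. Complete curves in $M_h$ are easy to get from Kodaira's construction \cite{Kod}, but its fibres have further deformations, and those degenerate. So one may ask whether every canonically polarized manifold which is not rigid has a singular stable degeneration.

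We will see that the answer is negative in each dimension $n\geq 2$, and we will determine the non-singular projective curves which occur as components.

\begin{theorem}\label{in.1}
Let $C$ be a non-singular connected projective curve and let $n\geq 2$. The following conditions are equivalent:
\begin{enumerate}
\item[a.] $C$ is defined over $\overline{\Q}$.
\item[b.] For some polynomial $h$ of degree $n$, the curve $C$ is isomorphic as a scheme to a connected component of $M_h$.
\end{enumerate}
\end{theorem}

We stress that all points of $M_h$ stand for \emph{non-singular} varieties with an ample canonical sheaf. Not even rational double points are allowed. We are not aware of an earlier example of a projective component of $M_h$ of positive dimension.

The curve $C$ may be rational or elliptic. This does not contradict the hyperbolicity of the moduli stack, shown in \cite{VZ}, since the manifolds have automorphisms.

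\begin{corollary}\label{in.2}
For each $n\geq 2$ there exist canonically polarized $n$-folds $X$ which are not rigid, and such that every family of stable varieties over a connected base, with one fibre isomorphic to $X$, is smooth.
\end{corollary}

\begin{corollary}\label{in.3}
For $C$ as in Theorem~\ref{in.1} a) and for $k\geq 1$, the symmetric product $S^kC$ is a connected component of a moduli scheme of canonically polarized $2k$-folds. In particular this holds for $\BP^k$.
\end{corollary}

In Corollary~\ref{in.3} the dimension of the manifolds grows with $k$. This can be avoided if one allows arbitrary polarizations. Let $P_h$ be the quasi-projective moduli scheme, constructed in \cite{V1}, of polarized manifolds with a semiample canonical sheaf, where polarizations are taken up to numerical equivalence. So the Picard variety does not contribute to the dimension of $P_h$.

\begin{theorem}\label{in.4}
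For each $k\geq 1$ there is a polynomial $h$ of degree three and a connected component of $P_h$ which is normal, projective and of dimension $k$, and which parametrizes threefolds with an ample canonical sheaf.
\end{theorem}

The work closest to ours is the one of Catanese and Rollenske \cite{CR}. They consider the coverings of Kodaira and Atiyah (\cite{Kod}, \cite{At}), ramified along disjoint graphs of automorphisms of a curve. They observe that one gets a \emph{rigid} Kodaira fibration if those automorphisms generate a group whose quotient is $\BP^1$ with three branch points. We use their idea in Section~\ref{ko}, where we arrange in addition that the whole triangle group acts on the fibration. The second known ingredient is Parshin's trick \cite{Pa}: a covering of a curve may ramify over just one point, and then there is no second branch point to collide with. It is recalled in Section~\ref{on}.

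Pulling back a rigid fibration $R\to B_1$ to such a covering $F_p\to B_1$ is not enough, because in a deformation the ramification points need not stay in one fibre. We prevent this by letting the Galois group act freely on the fibres of $R$, and by passing to the quotient. The resulting manifold $X_p$, constructed in Section~\ref{mo}, is an analog of a logarithmic transform of $R$. It has the same fibres as $R$, except for a double fibre over $p$. In Section~\ref{de} we show that $X_p$ has at most one infinitesimal modulus. By the elementary criterion in Section~\ref{cr} the manifolds $X_p$ then fill up a component of $M_h$. To identify this component with a given curve $C$, we need Belyi's Theorem, Everitt's Theorem on alternating quotients of Fuchsian groups, and a lemma on automorphisms of coverings, shown in Section~\ref{au}. Theorem~\ref{in.1} and its corollaries are proved in Section~\ref{pr}.

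For Theorem~\ref{in.4}, shown in Section~\ref{po}, we start from the well known complete families of curves obtained by iterating the covering construction (see \cite[Chapter 2]{HM}). The new point is that a single polarization on the third power of the curve forces the whole tower of coverings to deform.

Our results fall short of a description of all projective components. We do not know which singular curves or which varieties of higher dimension occur, nor whether Theorem~\ref{in.4} holds for canonical polarizations. All our manifolds have an infinite fundamental group, and the method says nothing about simply connected ones.

\begin{conventions}
All schemes are defined over $\C$. Curves are non-singular, connected and projective, if not stated otherwise.\\[.1cm]
$\bullet$ $T_X$ denotes the tangent sheaf of a manifold $X$.\\[.1cm]
$\bullet$ A \emph{Fuchsian group} is a discrete cocompact subgroup of ${\rm PSL}_2(\R)$, acting on the upper half plane $\BH$.\\[.1cm]
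$\bullet$ For a finitely generated group $\pi$ we write $\pi^{(1)}$ for the subgroup generated by all squares, and $\pi^{(2)}=(\pi^{(1)})^{(1)}$. Both are characteristic subgroups, $\pi/\pi^{(1)}$ is abelian, and $\pi/\pi^{(2)}$ is a finite $2$-group.\\[.1cm]
$\bullet$ If $q:Y\to Z$ is a Galois covering of manifolds with group $\Lambda$ and with a non-singular branch divisor $E$, we will use without further comment that $(q_*T_Y)^\Lambda=T_Z(-\log E)$.
\end{conventions}

\section{A criterion for the absence of a boundary}\label{cr}
\renewcommand{\thethm}{\arabic{section}.\arabic{thm}}

Let $M$ be one of the moduli schemes $M_h$ or $P_h$. For a point $x\in M$, given by $X$ or by $(X,\sL)$, the analytic germ $(M,x)$ is the quotient of the base $\Def_x$ of the universal deformation by a finite group. The Zariski tangent space $T^1_x$ of $\Def_x$ is $H^1(X,T_X)$ in the first case. In the second one it is the kernel of
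$$
\cup\, c_1(\sL):H^1(X,T_X)\longrightarrow H^2(X,\sO_X).
$$

\begin{lemma}\label{cr.1}
Let $T$ be an irreducible projective variety of dimension $k$ and let $\varphi:T\to M$ be a morphism with finite fibres. Assume that $\dim T^1_x\leq k$ for all $x\in\varphi(T)$. Then $\varphi(T)$ is a connected component of $M$, and $M$ is reduced and normal along $\varphi(T)$.
\end{lemma}
\begin{proof}
The image $\varphi(T)$ is closed, irreducible and of dimension $k$. So for $x\in\varphi(T)$ the germ $\Def_x$ has dimension at least $k$ and embedding dimension at most $k$. It is therefore non-singular of dimension $k$, and $M$ is normal of dimension $k$ in $x$. Hence $\varphi(T)$ is an irreducible component of $M$ which meets no other one.
\end{proof}

\begin{lemma}\label{cr.2}
Let $\varphi_i:T\to W_i$, for $i=1,2$, be finite surjective morphisms from an irreducible projective variety to normal varieties. Assume that for all $t$ in a dense open subset of $T$ one has $\varphi_1^{-1}(\varphi_1(t))=\varphi_2^{-1}(\varphi_2(t))$. Then there is an isomorphism $\iota:W_1\to W_2$ with $\iota\circ\varphi_1=\varphi_2$.
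\end{lemma}
\begin{proof}
The image of $T$ in $W_1\times W_2$ is finite and generically injective over both factors. So the two projections are finite and birational, hence isomorphisms.
\end{proof}

\section{Curves with prescribed automorphisms}\label{au}

The next lemma is in the spirit of Greenberg's realization of finite groups as automorphism groups of curves \cite{Gr}. However we are not allowed to vary the Fuchsian group, and it need not be maximal.

\begin{lemma}\label{au.1}
Let $\Gamma$ be a Fuchsian group and let $N'\subset\Gamma$ be of finite index. Then $N'$ contains a torsion free subgroup $N_1$, normal and of finite index in $\Gamma$, with $\Aut(\BH/N_1)=\Gamma/N_1$.
\end{lemma}
\begin{proof}
Fix $L>0$ such that a hyperbolic disc of radius $L/4$ has area at least $800\pi$. Call $N_1\subset N'$ \emph{admissible} if it is torsion free, normal and of finite index in $\Gamma$, and if all non-contractible loops in $\BH/N_1$ have length at least $L$. The group $\Gamma$ is residually finite, and it has only finitely many conjugacy classes of elements which are of finite order or of translation length less than $L$. So admissible subgroups exist.

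For $N_1$ admissible write $B_1=\BH/N_1$, $K=\Gamma/N_1$ and $K'=\Aut(B_1)$. Choose $N_1$ such that the index $[K':K]$ is minimal, and assume that $[K':K]\geq 2$.

Let $g$ be the genus of $B_1$. The area of $B_1$ is $4\pi(g-1)$ and discs of radius $L/4$ are embedded, hence $g>200$. For $1\neq k\in K'$ let $\phi(k)$ denote the number of fixed points. If $\gamma$ is a geodesic joining two of them, $k(\gamma)$ is a different geodesic with the same end points. Together they form a non-contractible loop, so the fixed points have distance at least $L/2$. Comparing areas one finds $\phi(k)\leq (g-1)/200$. The Hurwitz formula and the bound $|K'|\leq 84(g-1)$ give
$$
\sum_{k\neq 1}\phi(k)\leq 2g-2+2|K'|\leq 170(g-1).
$$
The character $\chi$ of $H_1(B_1,\Z)$ satisfies $\chi(1)=2g$ and $\chi(k)=2-\phi(k)$ for $k\neq 1$. Therefore
$$
\sum_{k\in K'}\chi(k)^2\leq 4g^2+336(g-1)+\frac{170}{200}(g-1)^2<7g^2.
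$$
Choose a prime $\ell>84(g-1)$ with $\ell\equiv 1$ modulo $|K'|$, and write $V=H_1(B_1,\F_\ell)$. Since $\ell$ is prime to $|K'|$,
\begin{equation}\label{eqau.1}
\dim\End_{K'}(V)=\frac{1}{|K'|}\sum_{k\in K'}\chi(k)^2<\frac{4g^2}{|K|}\leq \dim\End_K(V).
\end{equation}

\begin{claim}\label{au.2}
There is a $K$-submodule $W\subset V$ which is not stable under $K'$.
\end{claim}
\begin{proof}
By the choice of $\ell$ the module $V$ is a direct sum of absolutely irreducible $K$-modules $V_i$. Assume that all $K$-submodules are stable under $K'$. Then the projections to the $V_i$ are $K'$-linear. For $i\neq j$ the graph of a $K$-linear map $V_i\to V_j$ is a $K$-submodule, so this map is $K'$-linear as well. Those maps and the projections span $\End_K(V)$, contradicting \eqref{eqau.1}.
\end{proof}

Let $B_2=\BH/N_2\to B_1$ be the \'etale covering with Galois group $P=V/W$. As $W$ is stable under $K$, the group $N_2$ is normal in $\Gamma$, hence admissible. One has $|\Aut(B_2)|\leq 84(g-1)\cdot|P|$. So the index of the $\ell$-group $P$ in $\Aut(B_2)$ is smaller than $\ell$, and by Sylow's theorems $P$ is a normal subgroup. Then $\Aut(B_2)/P$ is a subgroup of $K'$ which contains $K$ and which stabilizes $W$. By Claim~\ref{au.2} it is a proper subgroup. Hence $[\Aut(B_2):\Gamma/N_2]<[K':K]$, contradicting the choice of $N_1$.
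\end{proof}

\section{Coverings ramified over one point}\label{on}

\begin{notations}\label{on.1}
Let $B$ be a curve of genus $g\geq 2$ and $p\in B$. The group $\pi=\pi_1(B\setminus\{p\})$ is free with generators $a_1,b_1,\ldots,a_g,b_g$, and $\gamma=\prod[a_i,b_i]$ is a loop around $p$. We call the Galois covering $F_p\to B$ defined by $\pi^{(2)}$ the \emph{Parshin covering} of $(B,p)$. Up to isomorphism its group $H=\pi/\pi^{(2)}$ only depends on $g$. Since $\pi^{(2)}$ is characteristic, each isomorphism of pointed curves lifts to the Parshin coverings.

Let $D_8$ be the dihedral group of order $8$, so $D_8^{(2)}=1$. Sending $a_1$ and $b_1$ to two generators of $D_8$, and the other $a_i$ and $b_i$ to $1$, one obtains a surjection $H\to D_8$ with $\gamma\mapsto [a_1,b_1]\neq 1$. On the other hand $\gamma\in\pi^{(1)}$, hence $\gamma^2\in\pi^{(2)}$. So $F_p\to B$ and its quotient with group $D_8$ are both \'etale outside of $p$, and both have ramification index $2$ over $p$.
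\end{notations}

Recall that a group is \emph{good} in the sense of Serre if each cohomology class of positive degree with values in a finite module vanishes on some subgroup of finite index. Subgroups of finite index of good groups are good. The fundamental group of a curve is good, and so is an extension of a good group by such a group (see \cite[I.2.6]{Se} and \cite{GJZ}).

\begin{lemma}\label{on.2}
Let $S$ be an aspherical projective manifold with a good fundamental group, for example a point, and let $\sC\to S$ be a smooth family of curves of genus $g\geq 2$. Then there exist a connected finite \'etale covering $T\to\sC$ and a Galois covering $\sF\to T\times_S\sC$ with group $H$, such that:
\begin{enumerate}
\item[i.] $\sF\to T$ is smooth.
\item[ii.] If $t\in T$ lies over $p\in\sC_s$, then $\sF_t\to\sC_s$ is the Parshin covering of $(\sC_s,p)$.
\item[iii.] $T$ is aspherical with a good fundamental group.
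\end{enumerate}
\end{lemma}
\begin{proof}
The manifold $\sC$ is aspherical with a good fundamental group, so iii) will hold for any choice of $T$. The complement $U$ of the diagonal in $\sC\times_S\sC$ is a fibre bundle over the first factor, with fibre $\sC_s\setminus\{p\}$. Dividing its homotopy sequence by $\pi^{(2)}$ one obtains an extension
$$
1\longrightarrow H\longrightarrow \Pi\longrightarrow \pi_1(\sC)\longrightarrow 1.
$$
The centralizer of $H$ has finite index in $\Pi$, and it is a central extension of its image in $\pi_1(\sC)$ by the center of $H$. By goodness this central extension splits over some subgroup $\pi_1(T)$ of finite index. The preimage of $\pi_1(T)$ in $\Pi$ is then $H\times\pi_1(T)$. The projection to $H$ defines an \'etale covering of $T\times_{\sC}U$, and we choose $\sF$ as the normalization of $T\times_S\sC$ in its function field. The branch divisor is a section of $T\times_S\sC\to T$. Along this section the covering is locally given by $(t,w)\mapsto (t,w^2)$, which implies i) and ii).
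\end{proof}

\section{Kodaira fibrations with an action of a triangle group}\label{ko}

\begin{setup}\label{ko.1}
Fix $m\geq 7$ and the Fuchsian triangle group
$$
\Delta=\langle x,y,z;\ x^m=y^m=z^m=xyz=1\rangle .
$$
Its commutator subgroup $N$ is torsion free, and $G=\Delta/N$ is equal to $(\Z/m)^2$, with basis $x,y$. The curve $B=\BH/N$ is the Fermat curve of degree $m$. The covering $B\to B/G=\BP^1$ has three branch points, hence
\begin{equation}\label{eqko.1}
H^1(B,T_B)^G=H^1(\BP^1,\sO_{\BP^1}(-1))=0.
\end{equation}
The non-trivial stabilizers of points of $B$ are the subgroups generated by $(1,0)$, by $(0,1)$ and by $(1,1)$. Consider
$$
s_0=(0,0),\ \ \ s_1=(1,2)\ \ \mbox{ and }\ \ s_2=(3,5).
$$
The elements $s_1$ and $s_2$ generate $G$, and none of $s_1$, $s_2$ and $s_2-s_1=(2,3)$ has a fixed point. So the graphs $D_i\subset B\times B$ of the $s_i$ are disjoint. Since $G$ is abelian, $D=D_0+D_1+D_2$ is invariant under the diagonal action of $G$.
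\end{setup}

\begin{lemma}\label{ko.2}
There is a connected Galois covering $R_0\to B\times B$, whose group is a $2$-group, such that:
\begin{enumerate}
\item[i.] $R_0$ is non-singular and the branch divisor is equal to $D$.
\item[ii.] The first projection $R_0\to B$ is smooth. Its Stein factorization is of the form $R_0\to B_0=\BH/N_0\to B$, with $N_0$ normal in $\Delta$.
\item[iii.] For each $\gamma\in\Delta$ the automorphism $(\gamma,\gamma)$ of $B_0\times B$ lifts to $R_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\pi=\pi_1(B\times B\setminus D)$ let $R_0$ be the normalization of $B\times B$ in the covering given by $\pi^{(2)}$. As $D$ is \'etale over the first factor, $R_0$ is non-singular and smooth over this factor.

For i) it remains to see that each $D_i$ lies in the branch locus. Let $u:B'\to B$ be the \'etale covering given by $\pi_1(B)^{(1)}$ and let $D'_i\subset B'\times B$ be the graph of $s_i\circ u$. The pullback under $s_i\circ u$ is zero on $H^1(B,\Z/2)$ and on $H^2(B,\Z/2)$. By the K\"unneth decomposition of the diagonal, the class of $D'_i$ is congruent modulo $2$ to the one of $B'\times\{{\rm pt}\}$. So for $i\neq j$ the divisor $D'_i+D'_j$ is divisible by $2$ in $H^2(B'\times B,\Z)$, hence in the Picard group, and it is the branch divisor of a double covering. The subgroup of $\pi$ corresponding to $B'\times B$ contains $\pi^{(1)}$. So the one corresponding to the double covering contains $\pi^{(2)}$, and $R_0$ dominates this double covering.

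Since $R_0\to B$ is smooth, $B_0\to B$ is \'etale, and $B_0=\BH/N_0$ for some $N_0\subset N$. The Galois group of $R_0$ acts transitively on the fibres of $B_0\to B$. Since $\pi^{(2)}$ is characteristic, the diagonal action of each element of $G$ lifts to $R_0$. Let $\widetilde G$ be the group of all those liftings. It acts on $B_0$. The automorphisms of $\BH$ which cover the action of some element of $\widetilde G$ on $B_0$ form a subgroup of $\Delta$ normalizing $N_0$. This subgroup contains $N$ and it maps onto $G$. Hence it is $\Delta$, which proves ii) and iii).
\end{proof}

We will use the following theorem of Everitt \cite{Ev}, conjectured by Higman: \emph{Each Fuchsian group has all but finitely many alternating groups among its quotients.}

\begin{constr}\label{ko.3} \ \\[.1cm]
{\bf Start.} \emph{Let $C$ be a curve defined over $\overline{\Q}$.}\\[.1cm]
By Belyi's Theorem \cite{Be} there is a finite morphism $C\to\BP^1$, \'etale outside of $\{0,1,\infty\}$. In~\ref{ko.1} choose for $m\geq 7$ a common multiple of the ramification indices. Then the monodromy factors through $\Delta$, and $C=\BH/\Gamma$ for a subgroup $\Gamma\subset\Delta$ of finite index.\\[.1cm]
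{\bf Step I.} \emph{The base curve.}\\[.1cm]
Lemma~\ref{au.1}, applied to $N'=N_0\cap\Gamma$, gives a curve $B_1=\BH/N_1$, \'etale over $B_0$ and over $B$, with
$$
K:=\Aut(B_1)=\Gamma/N_1\ \ \mbox{ and hence with }\ \ B_1/K=C.
$$
From now on $H$ denotes the group of the Parshin coverings of $B_1$.\\[.1cm]
{\bf Step II.} \emph{A group containing $H$.}\\[.1cm]
Choose a surjection $\rho:\Delta\to A$ to an alternating group on at least $|H|+2$ letters. The group $A$ contains the group of all permutations of the set $H$, and the latter contains $H$, acting by left translations. With this embedding:
\begin{equation}\label{eqko.2}
\mbox{Each automorphism of $H$ is the conjugation by an element of $A$.}
\end{equation}
Since $A$ is simple and not abelian, $\rho(N)=A$ and $\Delta/(N\cap\ker\rho)=G\times A$. So
$$
B_A=\BH/(N\cap\ker\rho)\longrightarrow B
$$
is an \'etale Galois covering with group $A$, and the action of $G$ on $B$ lifts to an action on $B_A$ which commutes with $A$.\\[.1cm]
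{\bf Step III.} \emph{The fibration.}\\[.1cm]
Using the second projection $R_0\to B$ we define
$$
R=B_1\times_{B_0}R_0\times_BB_A\longrightarrow B_1.
$$
\end{constr}

\begin{proposition}\label{ko.4} In Construction~\ref{ko.3} one has:
\begin{enumerate}
\item[(a)] $R\to B_1$ is smooth with connected fibres $R_b$.
\item[(b)] $R\to B_1\times B$ is a Galois covering, whose branch divisor is the pullback of $D$.
\item[(c)] $A$ acts freely on $R$, and trivially on $B_1$.
\item[(d)] Each $k\in K$ lifts to an automorphism of $R$ which commutes with $A$.
\end{enumerate}
\end{proposition}
\begin{proof}
A fibre of $R_0\to B_0$ is a connected Galois covering of $B$ with a $2$-group. Its function field is linearly disjoint from the one of $B_A$, and one obtains (a) and (b) from Lemma~\ref{ko.2}. The group $A$ acts freely on the factor $B_A$, which gives (c). For (d) represent $k$ by $\gamma\in\Gamma$. One lets it act by $k$ on $B_1$, by the lifting in~\ref{ko.2} iii) on $R_0$, and by the image of $\gamma$ in $G$ on $B_A$.
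\end{proof}

\section{Moving a double fibre}\label{mo}

We keep the notations from~\ref{ko.3}, we fix $n\geq 2$, and we write $r=n-1$.

\begin{constr}\label{mo.1}
For $p\in B_1$ let $F=F_p\to B_1$ be the Parshin covering, and choose an identification of its Galois group with $H$. Consider
$$
g_1:Y_1=F\times_{B_1}R\longrightarrow F
$$
and its $r$-fold fibre product $g:Y=Y_1\times_F\cdots\times_FY_1\to F$. The group $H$ acts on $F$ and, as a subgroup of $A$, on $R$. By~\ref{ko.4} (c) the diagonal action on $Y$ is free. So
$$
X_p=Y/H
$$
is a connected projective manifold of dimension $n$, and $g$ induces a morphism
$$
f_p:X_p\longrightarrow F/H=B_1
$$
with connected fibres. For $b\neq p$ the fibre over $b$ is isomorphic to $R_b^r$. The divisor $f_p^*(p)$ is twice a reduced divisor, since this holds for its pullback to $Y$.
\end{constr}

\begin{notations}\label{mo.2}
We write $v:F\to B_1\to B$ for the composite, $Z=F\times B$, and $E_i\subset Z$ for the graph of $s_i\circ v$. By~\ref{ko.4} (b) the morphism $q:Y_1\to Z$ is a Galois covering with branch divisor $E=E_0+E_1+E_2$. Its group will be denoted by $\Lambda$, and the ramification index over $E_i$ by $e_i\geq 2$.
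\end{notations}

\begin{lemma}\label{mo.3}
The sheaf $\omega_{Y_1/F}$ is nef and big, and $\omega_{X_p}$ is ample.
\end{lemma}
\begin{proof}
The class of $\omega_{Y_1/F}$ is the pullback of
$$
\Theta=\pr_2^*K_B+\sum_{i=0}^2\Big(1-\frac{1}{e_i}\Big)E_i.
$$
For $\delta=\deg(v^*K_B)>0$ one has $\pr_2^*K_B\cdot E_i=\delta$ and $E_i^2=-\delta$. The $E_i$ are disjoint, so $\Theta\cdot E_i=\delta/e_i>0$. Hence $\Theta$ is nef and $\Theta^2>0$.

The sheaf $\omega_{Y_1/F}$ is also $g_1$-ample, so $\omega_{Y_1/F}^r\otimes g_1^*\omega_F$ is ample. The restriction of its $r$-fold exterior tensor product to $Y\subset Y_1^r$ is $\omega_Y^r$. Thus $\omega_Y$ is ample, and $Y\to X_p$ is \'etale.
\end{proof}

\begin{proposition}\label{mo.4} \
\begin{enumerate}
\item The isomorphism class of $X_p$ does not depend on the identification of the Galois group with $H$.
\item For $k\in K$ one has $X_{k(p)}\cong X_p$.
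\item There is a finite set $\Sigma\subset B_1$ such that for $p\notin\Sigma$ and for all $p'\in B_1$, the existence of an isomorphism $X_{p'}\cong X_p$ implies that $p'\in K\cdot p$.
\end{enumerate}
\end{proposition}
\begin{proof}
By \eqref{eqko.2} two identifications differ by the conjugation with some $a\in A$. The automorphism of $Y$ which is the identity on $F$ and which is $a$ on each factor $R$ transforms one of the two groups of diagonal automorphisms to the other. This gives (1).

The automorphism $k$ lifts to an isomorphism $F_p\to F_{k(p)}$, and by (1) we may assume that the latter is $H$-equivariant. Together with the lifting of $k$ in~\ref{ko.4} (d) it defines the isomorphism in (2).

For (3) fix two different points $b_1,b_2\in B_1$. By the theorem of de Franchis there are only finitely many non-constant morphisms from $R_{b_1}$ or $R_{b_2}$ to $B_1$. Let $\Sigma$ be the union of their branch loci.

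Consider $p\notin\Sigma$ and an isomorphism $\vartheta:X_{p'}\to X_p$. Choose $b\in\{b_1,b_2\}$ different from $p'$. The fibre $f_{p'}^{-1}(b)\cong R_b^r$ is covered by the copies of $R_b$ parallel to the $r$ factors. If $f_p\circ\vartheta$ were non-constant on one of them, the pullback of $p$ to this curve would be divisible by $2$, and $p$ would lie in $\Sigma$. Hence $f_p\circ\vartheta$ contracts $f_{p'}^{-1}(b)$. All fibres of $f_{p'}$ are connected and numerically equivalent, so all of them are contracted. One obtains $f_p\circ\vartheta=\alpha\circ f_{p'}$ for some $\alpha:B_1\to B_1$. Since $f_p$ has connected fibres, $\alpha$ lies in $\Aut(B_1)=K$. Comparing the multiple fibres one finds $\alpha(p')=p$.
\end{proof}

\section{Infinitesimal deformations}\label{de}

\begin{proposition}\label{de.1}
For all $p\in B_1$ one has $\dim H^1(X_p,T_{X_p})\leq 1$.
\end{proposition}

We use the notations from~\ref{mo.1} and~\ref{mo.2}. First we show that a deformation of $Y$ is determined by the induced deformation of $F$.

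\begin{lemma}\label{de.2}
One has $H^1(Y,g^*T_F)=H^1(F,T_F)$, and the differential of $g$ induces an injection
$$
\tau:H^1(Y,T_Y)\longrightarrow H^1(F,T_F).
$$
\end{lemma}
\begin{proof}
The sheaf $R^1g_*\sO_Y$ is a direct sum of copies of the dual of $g_{1*}\omega_{Y_1/F}$. The latter is nef by \cite{Fu}, so it has no non-zero morphism to $T_F$. Hence $H^0(F,R^1g_*\sO_Y\otimes T_F)=0$, and the first statement follows from the Leray spectral sequence.

For the second one it is sufficient to show that $H^1(Y,T_{Y/F})=0$. The sheaf $T_{Y/F}$ is the direct sum of the $r$ pullbacks of $T_{Y_1/F}$, and $g_{1*}T_{Y_1/F}=0$. By the K\"unneth formula $g_*T_{Y/F}=0$, and $R^1g_*T_{Y/F}$ is the direct sum of $r$ copies of $R^1g_{1*}T_{Y_1/F}$. So
$$
H^1(Y,T_{Y/F})=\bigoplus^rH^1(Y_1,\omega_{Y_1/F}^{-1}).
$$
This is zero by Lemma~\ref{mo.3} and by the Kawamata-Viehweg Vanishing Theorem.
\end{proof}

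\begin{lemma}\label{de.3}
The image of $\tau$ lies in the kernel of
$$
dv:H^1(F,T_F)\longrightarrow H^1(F,v^*T_B).
$$
\end{lemma}
\begin{proof}
The differential of the first projection $Y\to Y_1$, followed by the restriction to the diagonal $Y_1\subset Y$, gives a map $H^1(Y,T_Y)\to H^1(Y_1,T_{Y_1})$ which is compatible with $\tau$. So we may assume that $Y=Y_1$.

The Galois group $\Lambda$ of $q:Y\to Z$ acts trivially on $F$. By Lemma~\ref{de.2} it acts trivially on $H^1(Y,T_Y)$, and therefore
$$
H^1(Y,T_Y)=H^1(Y,T_Y)^\Lambda=H^1(Z,T_Z(-\log E)).
$$
Let $\zeta$ be an element of this space. Its image in
$$
H^1(Z,T_Z)=H^1(F,T_F)\oplus H^1(B,T_B)
$$
is of the form $(\xi,\eta)$, with $\xi=\tau(\zeta)$. By the exact sequence
$$
0\longrightarrow T_Z(-\log E)\longrightarrow T_Z\longrightarrow\bigoplus_{i=0}^2N_{E_i/Z}\longrightarrow 0
$$
the class $(\xi,\eta)$ maps to zero in $H^1(E_i,N_{E_i/Z})$. The normal sheaf of the graph $E_i$ is $(s_i\circ v)^*T_B$, and this condition reads $d(s_i\circ v)(\xi)=(s_i\circ v)^*\eta$. Write $\eta_i\in H^1(B,T_B)$ for the transform of $\eta$ under $s_i^{-1}$. Applying $(ds_i)^{-1}$ one obtains
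\begin{equation}\label{eqde.1}
dv(\xi)=v^*\eta_i\ \ \mbox{ for }\ \ i=0,1,2.
\end{equation}
The trace map shows that $v^*:H^1(B,T_B)\to H^1(F,v^*T_B)$ is injective. So $\eta=\eta_0=\eta_1=\eta_2$. Since $s_1$ and $s_2$ generate $G$, the class $\eta$ is $G$-invariant, hence zero by \eqref{eqko.1}. Now \eqref{eqde.1} says that $dv(\xi)=0$.
\end{proof}

\begin{proof}[Proof of~\ref{de.1}]
Let $\sQ$ be the cokernel of $dv:T_F\to v^*T_B$. As $v^*T_B$ has no sections, the kernel in Lemma~\ref{de.3} is $H^0(F,\sQ)$. The maps $\tau$ and $dv$ are $H$-equivariant, and one obtains an injection
$$
H^1(X_p,T_{X_p})=H^1(Y,T_Y)^H\longrightarrow H^0(F,\sQ)^H.
$$
Since $B_1\to B$ is \'etale, $\sQ$ is supported in the points of $F$ lying over $p$, and by~\ref{on.1} it has length one in each of them. The group $H$ permutes those points transitively. So an invariant section of $\sQ$ is determined by its value in one point.
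\end{proof}

\section{The proof of Theorem~\ref{in.1} and of its corollaries}\label{pr}

\begin{proof}[Proof of Theorem~\ref{in.1}]
The moduli stack of canonically polarized manifolds is defined over $\Q$, and the formation of its coarse moduli space commutes with field extensions. So all connected components of $M_h$ are defined over $\overline{\Q}$, and b) implies a).

Assume a) and perform the Construction~\ref{ko.3}. Lemma~\ref{on.2}, for $S$ a point and for $\sC=B_1$, gives a curve $T$, a finite \'etale morphism $\sigma:T\to B_1$, and a family $\sF\to T\times B_1$ of Parshin coverings. The quotient
$$
\sX=(\sF\times_{B_1}R\times_{B_1}\cdots\times_{B_1}R)/H\longrightarrow T,
$$
with $r$ factors $R$, is smooth and projective over $T$. By~\ref{mo.4} (1) its fibre over $t$ is isomorphic to $X_{\sigma(t)}$. By Lemma~\ref{mo.3} this family induces a morphism $\varphi:T\to M_h$, for some $h$ of degree $n$.

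By~\ref{mo.4} (3) the morphism $\varphi$ is not constant, so it has finite fibres. Proposition~\ref{de.1} allows to apply Lemma~\ref{cr.1} with $k=1$. Hence $\varphi(T)$ is a connected component of $M_h$, and with its scheme structure it is a non-singular projective curve. Let $\psi$ be the composite of $\sigma$ and of $B_1\to B_1/K=C$. By~\ref{mo.4} (2) and (3) the fibres of $\varphi$ and $\psi$ through $t$ coincide whenever $\sigma(t)\notin\Sigma$. Lemma~\ref{cr.2} gives an isomorphism $\iota:C\to\varphi(T)$ with $\iota\circ\psi=\varphi$.
\end{proof}

The equality $\iota\circ\psi=\varphi$ shows that the exceptional set in~\ref{mo.4} (3) is not needed. So $X_p\cong X_{p'}$ if and only if $p$ and $p'$ have the same image in $C$.

\begin{proof}[Proof of Corollary~\ref{in.2}]
The coarse moduli space of stable varieties is separated, and it contains $M_h$ as an open subspace (see \cite{Kol}). A projective connected component of $M_h$ is open and closed in this space. So one can choose for $X$ any of the manifolds $X_p$.
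\end{proof}

\begin{proof}[Proof of Corollary~\ref{in.3}]
Consider the family $\sX\to T$ for $n=2$, the product family $\sX^k\to T^k$, and the induced morphism $\varphi_k$ from $T^k$ to the moduli scheme. The surfaces $X_p$ have no vector fields. By the K\"unneth formula and by Proposition~\ref{de.1} each fibre $X$ of $\sX^k\to T^k$ satisfies $\dim H^1(X,T_X)\leq k$.

A morphism from a product of two curves to a curve of genus at least two factors through one of the projections. Since $f_p$ has connected fibres and a double fibre, $X_p$ is not a product of curves. By \cite{BHPS} the decomposition of a canonically polarized manifold as a product of indecomposable factors is unique. Hence $\varphi_k$ has the same fibres as the finite morphism $T^k\to S^kC$ induced by $\psi$. The corollary follows from the Lemmata~\ref{cr.1} and~\ref{cr.2}.
\end{proof}

\section{Polarized threefolds and the proof of Theorem~\ref{in.4}}\label{po}

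\begin{constr}\label{po.1} \ \\[.1cm]
{\bf Step I.} \emph{A complete family of towers of curves.}\\[.1cm]
Let $T_0$ be a point and let $\sF_0=B$ be the Fermat curve in~\ref{ko.1}, with the action of $H_0=G$. Given $\sF_{i-1}\to T_{i-1}$, apply Lemma~\ref{on.2} and pass to the quotient $H_i=D_8$ of the Galois group, described in~\ref{on.1}. One obtains a finite \'etale covering $T_i\to\sF_{i-1}$ and a smooth family of curves $\sF_i\to T_i$. So $T=T_k$ is a connected projective manifold of dimension $k$. We write $\sF=\sF_k$. Each point of $T$ defines a tower
$$
F=F_k\longrightarrow F_{k-1}\longrightarrow\cdots\longrightarrow F_0=B,
$$
where $F_i\to F_{i-1}$ is a Galois covering with group $H_i$ and with exactly one branch point $p_i$.

The morphism from $T$ to the moduli scheme of curves has finite fibres. In fact, $\Aut(F_k)$ is finite, so the isomorphism class of $F_k$ leaves finitely many possibilities for the one of $(F_{k-1},p_k)$, and one concludes by induction on $k$.\\[.1cm]
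{\bf Step II.} \emph{An endomorphism which remembers the tower.}\\[.1cm]
For $i\geq 1$ let $V_i$ be the orthogonal complement of $H^1(F_{i-1},\Q)$ in $H^1(F_i,\Q)$, and write $V_0=H^1(B,\Q)$. Then $H^1(F,\Q)$ is the orthogonal sum of $V_0,\ldots,V_k$. The algebra
$$
\fA=\Q[H_0]\times\cdots\times\Q[H_k]
$$
acts on $H^1(F,\Q)$, with the $i$-th factor acting on $V_i$. The involution $\dagger$ of $\fA$ which inverts the group elements corresponds to the adjoint for the cup product.

The algebra $\fA\otimes\R$ is a product of copies of $\R$, $\C$ and $M_2(\R)$, with their standard involutions. Each of those factors is generated by one element and its adjoint: one can take $0$, $\sqrt{-1}$ and a non-zero nilpotent matrix, respectively. Adding pairwise different real scalars to those elements, one obtains some $e\in\fA\otimes\R$ for which the identities of all factors are polynomials in $e$. Hence $e$ and $e^\dagger$ generate $\fA\otimes\R$. This is an open condition, and we can choose $e\in\fA$.\\[.1cm]
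{\bf Step III.} \emph{The polarization.}\\[.1cm]
For $\gamma\in H_i$ the pullback of the graph of $\gamma$ is a divisor on $\sF\times_T\sF$. Up to a positive factor it acts on $H^1(F,\Q)$ as the projection to $H^1(F_i,\Q)$, followed by $\gamma$. Those operators span the image of $\fA$. So, replacing $e$ by a multiple, there is a divisor $\Xi$ on $\sF\times_T\sF$ which acts as $e$ on all fibres. Let $\Xi_0$ be the diagonal. On $\sF^3=\sF\times_T\sF\times_T\sF$ consider
$$
\sL=\sO_{\sF^3}(\pr_{12}^*\Xi_0+\pr_{23}^*\Xi_0+\pr_{13}^*\Xi)\otimes\omega_{\sF^3/T}^a.
$$
For $a\gg 0$ this sheaf is ample over $T$, and one obtains a morphism $\varphi:T\to P_h$. The threefold $F^3$ determines $F$, so by Step I the fibres of $\varphi$ are finite.
\end{constr}

By Lemma~\ref{cr.1}, Theorem~\ref{in.4} follows from:

\begin{claim}\label{po.2}
For all $x\in\varphi(T)$ one has $\dim T^1_x\leq k$.
\end{claim}
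\begin{proof}
For $\xi\in H^1(F_i,T_{F_i})$ let $\theta(\xi)$ be the endomorphism of $H^1(F_i,\C)$ which is the cup product $H^{1,0}\to H^{0,1}$ on $H^{1,0}$, and zero on $H^{0,1}$. It satisfies $\theta(\xi)^\dagger=-\theta(\xi)$. The curve $F_i$ dominates the plane curve $B$, so it is not hyperelliptic. By Noether's Theorem $\theta$ is injective.

Let $(\xi_1,\xi_2,\xi_3)$ be an element of
$$
T^1_x\subset H^1(F^3,T_{F^3})=H^1(F,T_F)^{\oplus 3}.
$$
For $i<j$ regard the K\"unneth component of $c_1(\sL)$ in $\pr_i^*H^1(F)\otimes\pr_j^*H^1(F)$ as an endomorphism $c_{ij}$ of $H^1(F)$. So $c_{12}=c_{23}={\rm id}$ and $c_{13}=e$. The vanishing of the cup product with $c_1(\sL)$ says that
$$
\theta(\xi_j)\circ c_{ij}=c_{ij}\circ\theta(\xi_i)\ \ \mbox{ for }\ \ i<j.
$$
Hence $\xi_1=\xi_2=\xi_3$, and $\theta(\xi_1)$ commutes with $e$. Then it commutes with $e^\dagger$, and with all of $\fA$.

Write $U_i$ for the space of all $\xi\in H^1(F_i,T_{F_i})$ such that $\theta(\xi)$ commutes with $\Q[H_0]\times\cdots\times\Q[H_i]$. We have embedded $T^1_x$ in $U_k$, and we will show that $\dim U_i\leq i$.

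The action of $H_i$ on $H^1(F_i,\Q)$ is given by elements of this algebra. So the injectivity of $\theta$ implies that $U_i\subset H^1(F_i,T_{F_i})^{H_i}$. In particular $U_0=0$, by \eqref{eqko.1}. For $i\geq 1$ consider
$$
H^1(F_i,T_{F_i})^{H_i}=H^1(F_{i-1},T_{F_{i-1}}(-p_i))\longrightarrow H^1(F_{i-1},T_{F_{i-1}}).
$$
The kernel of this map is one dimensional. If $\xi'$ denotes the image of $\xi$, then $\theta(\xi')$ is the restriction of $\theta(\xi)$ to $H^1(F_{i-1},\C)$. So $U_i$ maps to $U_{i-1}$, and $\dim U_i\leq\dim U_{i-1}+1$.
\end{proof}

\end{document}
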